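# Solution of the Hurwitz problem for rational functions with spread ramification

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

For a partition $\Lambda$ of $n$ into $\ell$ parts put $v(\Lambda)=n-\ell$. The local degrees of a rational function of degree $n$ over its critical values form non-trivial partitions $\Pi_1,\dots,\Pi_q$ of $n$, and by the Riemann–Hurwitz formula
$$v(\Pi_1)+\dots+v(\Pi_q)=2n-2. \tag{1}$$
A collection $\Pi$ of non-trivial partitions satisfying (1) is called a *passport* of degree $n$. It is *realizable* if it comes from a rational function. The Hurwitz existence problem [6] asks which passports are realizable; see [16] for a survey.

The answer is known when one partition has one part (Thom [19]) or two parts (Pakovich [13]; see [1] for higher genus). It is also known when all partitions but two have a single part greater than 1 (Boccara [2], Song and Xu [18]). Wei [20] showed that $\Pi$ is realizable if $q>\ell+1$, where $\ell$ is the least number of parts of its partitions; note that $\ell$ may be as large as about $n/3$. Recently Song, Wen and Zhang [17] proved the conjecture of Edmonds, Kulkarni and Stong [3] that every passport of prime degree is realizable.

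In composite degree there are many non-realizable passports. Pascali and Petronio [15] and Pakovich [14] explained large families of them by means of spherical orbifolds, that is, of finite rotation groups. In this paper we prove a converse. As soon as a small fraction of the ramification is spread over many points, the finite rotation groups give the *only* obstructions. This leads to a necessary and sufficient condition for realizability, with no restriction on the lengths of the partitions or on the arithmetic of $n$.

To state it we need some notation. Let $\Gamma\subset PSU(2)$ be a finite non-cyclic group, and let $\theta=\theta_\Gamma$ be the quotient map of $\mathbb{CP}^1$ by $\Gamma$ (see [7]). It has three critical values $c_1,c_2,c_3$, over which its local degrees $(a_1,a_2,a_3)$ are $(2,2,d)$, $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$. We have $\sum 1/a_i=1+2/|\Gamma|$. A point $\omega\in\theta^{-1}(c_i)$ is called a *vertex of type $i$*. Let $X_\omega\in SU(2)$ be the matrix with eigenvalue $\exp(-\pi\sqrt{-1}/a_i)$ on the line $\omega$. It acts as the rotation through $2\pi/a_i$ about $\omega$, and $X_\omega^{a_i}=-1$.

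A *$\Gamma$-labelling* of three partitions $\Lambda_1,\Lambda_2,\Lambda_3$ of $n$ assigns to each part $e$ of $\Lambda_i$ a vertex $\omega(e)$ of type $i$ so that, for some order of the factors,
$$\prod_e X_{\omega(e)}^{\,e}=(-1)^n. \tag{2}$$
It is *irreducible* if the factors have no common eigenline. Say that $\Pi$ is *unobstructed* if the following conditions hold:

1) no two of its partitions have all their parts divisible by a common integer greater than 1;

2) if two of its partitions together contain exactly two odd parts, then every other partition has greatest common divisor 1;

3) every ordered triple of its partitions has an irreducible $\Gamma$-labelling for each of the groups $\Gamma=A_4,S_4,A_5$.

For a given triple, condition 3) is a finite check, which depends only on $n$ and the parts modulo 120.

A *Klein function* is, up to Möbius transformations, either $z^d$ with $d\ge2$, or a function $F$ such that $\theta_\Gamma=F\circ\theta_H$, where $\theta_H$ is the quotient map by a cyclic (possibly trivial) subgroup $H\subset\Gamma$. Attach the partitions of a passport $\Sigma$ to distinct points of the sphere, and the trivial partition to all other points. Over each point $c$ collect the parts attached to the points $y\in F^{-1}(c)$, each multiplied by $\deg_yF$. The resulting passport is called a *composition* of $F$ with $\Sigma$. It depends only on finitely many combinatorial choices, and it is realizable if $\Sigma$ is.

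Finally, say that $\Pi$ is *$C$-spread* if it has a subcollection $\mathcal D$ whose total ramification $s=\sum_{\Lambda\in\mathcal D}v(\Lambda)$ satisfies
$$s\ge Cn^{3/4}\log n,\qquad s>10\,v(\Lambda)\ \text{ for all }\Lambda\in\mathcal D. \tag{3}$$
For large $C$, every passport with $q\ge 2Cn^{3/4}\log n$ is $C$-spread: take for $\mathcal D$ the less ramified half of its partitions. But $q$ may also stay bounded, since $\mathcal D$ may consist of eleven partitions.

**Theorem.** *There is an absolute constant $C$ such that every unobstructed $C$-spread passport is realizable. An arbitrary $C$-spread passport is realizable if and only if it is obtained from an unobstructed $C$-spread passport by a finite, possibly empty, sequence of compositions with Klein functions.*

Zieve conjectured that a passport is realizable if each of its partitions has greatest common divisor 1, apart from certain Euclidean cases (see [16], and [9] for a reduction to $q=3$). The Theorem implies this conjecture for spread passports.

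**Corollary.** *A $C$-spread passport in which every partition has greatest common divisor $1$ is realizable.*

The polyhedral groups cannot be omitted from the criterion. For $n\equiv48\pmod{60}$ take
$$\{2,\dots,2\},\qquad\{3,\dots,3\},\qquad\{1,1,1,5,\dots,5\}$$
together with $(n+12)/30$ copies of $\{2,1,\dots,1\}$. Conditions 1) and 2) hold. However, for $\Gamma=A_5$ equality (2) requires three matrices at distance $\pi/5$ from $1$ in $SU(2)=S^3$ to have product $-1$, which is impossible. By Lemma 2.4 below this passport is not realizable.

The Theorem does not cover passports whose ramification is concentrated over a few points, in particular those with $q=3$. We expect that the first inequality in (3) can be replaced by $s\ge C$, but we do not prove this.

Our approach is to lower the degree by passing to characteristic $p$. We show that a passport of degree $pm$ with enough simple critical values is realizable if its parts can be grouped so as to give $p$ times a realizable passport of degree $m$. The idea of reducing modulo a prime dividing the degree comes from [17]; in place of the stable reduction used there we count dimensions. The grouping can be chosen so that the smaller passport has only a few irregular parts. It is then realized either by [18] or by solving a Riemann–Hilbert problem with few apparent singularities, a classical device (see [12]). Equality (2) is a form of the holonomy condition for spherical metrics of Mondello and Panov [10]. Related existence theorems for branched projective structures on closed surfaces are proved in [4] and [8].

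The paper is organized as follows. In Section 2 we reduce the problem to passports with many simple critical values and treat obstructed passports. Section 3 contains the argument in characteristic $p$, and Section 4 deals with passports having few irregular parts. In Section 5 we prove the Theorem and the Corollary.

## 2. Preliminaries and notation

### 2.1. Passports and permutations

We allow trivial partitions to be added to a passport or deleted from it. A partition $\{e,1,\dots,1\}$ with $e\geq2$ is called a *hook*, and it is called *simple* if $e=2$.

By the Riemann existence theorem, $\Pi$ is realizable if and only if there are permutations of cycle types $\Pi_1,\dots,\Pi_q$ which have product $1$ and generate a transitive group. The order of the partitions is irrelevant, and the critical values may be prescribed arbitrarily. We use two known results.

**(T)** *A passport containing the partition $\{n\}$ is realizable* ([19]; see also [3], Proposition 5.2).

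**(SX)** *A passport consisting of hooks and of two further partitions, whose parts taken together have greatest common divisor $1$, is realizable* ([18], Theorem 1.1).

**Lemma 2.1.** (a) *Let $\Pi$ be realizable, let $e$ be a part of $\Pi_1$, and let $B_0,\dots,B_h$ be partitions of $e$ with $\sum v(B_j)=e-1$. Replace $e$ by the parts of $B_0$, and add $B_1,\dots,B_h$, completed by ones, as new partitions. The resulting passport is realizable. In particular, a part may be split in two at the price of adding one simple partition.*

(b) *Let $\Pi'$ and $\Pi''$ be realizable. Form the partitions $\Pi_i'\cup\Pi_i''$, replace a part of $\Pi'_1$ and a part of $\Pi''_1$ by their sum, and add one simple partition. The resulting passport is realizable. So is the passport formed by the partitions $\Pi_i'\cup\Pi_i''$ and two simple partitions.*

*Proof.* By (T), a cycle of length $e$ is a product of permutations of its support of types $B_0,\dots,B_h$. This gives (a). For (b), let the two tuples of permutations act on a disjoint union, and let $\tau$ be a transposition joining the two chosen cycles. Insert $\tau\cdot\tau$ next to the first permutation and multiply one copy of $\tau$ into it. The last statement then follows from (a). $\square$

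### 2.2. Reduction to simple partitions

The proof of the next lemma borrows the minimization procedure for finite automata (see [11]).

**Lemma 2.2.** *Suppose that a realizable passport contains a hook $\{e,1,\dots,1\}$ and, in addition, a simple partition. Suppose also that*
$$\sum_{\text{hooks }\Lambda}\min\{v(\Lambda),e-1\}>2(e-1).$$
*Then the passport in which these two partitions are replaced by $\{e+1,1,\dots,1\}$ is realizable.*

*Proof.* Take a realizing tuple $(\tau,\sigma_1,\dots,\sigma_k)$, where $\tau$ is a transposition and $\sigma_1$ is an $e$-cycle with support $S$. Put $\pi_j=\sigma_1\cdots\sigma_j$. Since $\pi_k=\tau$, the $\pi_j$ generate the whole monodromy group. Write $x\sim_h y$ if, for every product $g$ of at most $h$ of the $\pi_j$, the points $gx$ and $gy$ are both in $S$ or both outside $S$. Let $d$ be the least $h$ for which the two points moved by $\tau$ are not $\sim_h$-equivalent, and put $d=\infty$ if there is no such $h$.

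If $d=0$, then $\tau\sigma_1$ is an $(e+1)$-cycle and $(\tau\sigma_1,\sigma_2,\dots,\sigma_k)$ is the tuple required.

Let $0<d<\infty$. Then for some $j$ the points moved by $\tau'=\pi_j\tau\pi_j^{-1}$ are not $\sim_{d-1}$-equivalent. The tuple
$$(\tau',\sigma_1,\dots,\sigma_j,\tau\sigma_{j+1}\tau,\dots,\tau\sigma_k\tau)$$
has product $1$ and generates the same group. Its partial products are $\pi_i'=\pi_i$ for $i\le j$ and $\pi'_i=\tau'\pi_i\tau$ for $i>j$. If $d\ge2$, then $\tau$ preserves each class of $\sim_{d-1}$ and $\tau'$ preserves each class of $\sim_{d-2}$. Hence $\pi'_ix\sim_{d-2}\pi_ix$ for all $i$ and $x$. By induction on $h$, the relations $\sim_h$ of the two tuples coincide for $h\le d-1$; for $d=1$ this is trivial. So the new tuple has a smaller value of $d$, and we arrive at $d=0$ after finitely many steps.

It remains to exclude $d=\infty$. In this case the intersection of the relations $\sim_h$ is invariant under the monodromy group, and its classes have a common size $b$ with $2\le b\le e$. So the corresponding rational function decomposes as $f=f_1\circ f_2$ with $\deg f_2=b$. Let $x$ be the critical point of $f$ belonging to a hook $\Lambda$. If $f_1$ is unramified at $f_2(x)$, then $\deg_xf_2=v(\Lambda)+1$. Otherwise all points of $f_2^{-1}(f_2(x))$ are critical for $f$, so $\deg_xf_2=b$. Therefore
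$$2b-2\ \ge\sum_{\text{hooks}}\min\{v(\Lambda),b-1\}\ \ge\ \frac{b-1}{e-1}\sum_{\text{hooks}}\min\{v(\Lambda),e-1\}\ >\ 2b-2,$$
a contradiction. $\square$

**Lemma 2.3.** *Let $\mathcal D$ be a subcollection of $\Pi$ of total ramification $s$ such that $s>10v(\Lambda)$ for all $\Lambda\in\mathcal D$. If the passport obtained by replacing $\mathcal D$ with $s$ simple partitions is realizable, then so is $\Pi$.*

*Proof.* Let $V=\max_{\Lambda\in\mathcal D}v(\Lambda)$. Divide $\mathcal D$ into families, each of total ramification $w$ with $2V\le w<5V$. Using Lemma 2.2 repeatedly, combine the $s$ simple partitions into hooks $\{w+1,1,\dots,1\}$, one for each family. The lemma applies at every step. Indeed, the hooks replacing $\mathcal D$ always have $v<5V$ and total ramification $s$, and $e-1<5V$, so the sum in Lemma 2.2 is at least $s(e-1)/(5V)>2(e-1)$.

The parts greater than 1 of any member of a family have sum at most $2V\le w+1$. Hence Lemma 2.1(a), with $B_0$ trivial, turns each hook into its family. $\square$

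### 2.3. Obstructed passports

**Lemma 2.4.** *Let $f$ realize $\Pi$. Then every triple of partitions of $\Pi$ has a $\Gamma$-labelling for every $\Gamma$. If $\Pi$ is obstructed, then $f=F\circ h$ for a Klein function $F$ and a rational function $h$.*

*Proof.* We may assume that the three partitions lie over $c_1,c_2,c_3$, and that $\infty$ is a non-critical point of $f$ outside these fibres. Consider the multivalued functions
$$w=\theta^{-1}\circ f,\qquad y=(w')^{-1/2}(1,w).$$
The monodromy of $w$ lies in $\Gamma$, and that of $y$ lifts it to $SU(2)$.

At a point of local degree $e$ over $c_i$, a branch of $w$ tends to a vertex $\omega$ of type $i$ with exponent $\lambda=e/a_i$. After a unitary change of basis, $y$ behaves there as $(\zeta^{(1-\lambda)/2},\zeta^{(1+\lambda)/2})$ in a local coordinate $\zeta$. So its local monodromy is $-X_\omega^e$. At any other point of local degree $e$ the local monodromy is $(-1)^{e-1}$. The product of all these matrices is $1$. By (1), the number of parts of the three partitions plus the ramification of the other partitions is congruent to $n$ modulo 2. This gives (2).

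If this labelling is reducible, the monodromy group $H$ of $w$ is cyclic. Then $h=\theta_H\circ w$ is rational, and $f=F\circ h$ where $\theta=F\circ\theta_H$. This happens whenever 3) fails. It also happens when 2) fails, since for a suitable dihedral group only two factors in (2) are non-scalar. Finally, if 1) fails, then $f$ is a power up to a Möbius transformation. $\square$

**Lemma 2.5.** *If $F$ is a Klein function and the passport of $F\circ h$ is $C$-spread, then so is the passport of $h$.*

*Proof.* Over a critical value, $F$ has at most two unramified points, because they come from fixed points of $H$. So it has at most $\frac12\deg F$ of them, and the partition of $F\circ h$ over this value has at most $n/2$ ones. A member of $\mathcal D$ has $v<n/5$, and hence more than $n/2$ ones. Thus the members of $\mathcal D$ lie over non-critical values of $F$ and are unions of partitions of $h$. These partitions of $h$ satisfy (3) with the same $s$. $\square$

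## 3. Passports with $n=pm$

**Proposition 3.1.** *Let $n=pm$, where $p>m$ is a prime. Let $\Pi$ consist of partitions $\Pi_1,\dots,\Pi_k$ and of $s\ge2m-2$ simple partitions. Suppose that the parts of each $\Pi_i$ are divided into groups with sums divisible by $p$, and let $G_i$ be the partition of $m$ formed by these sums divided by $p$. If $G_1,\dots,G_k$ belong to a realizable passport of degree $m$, then $\Pi$ is realizable.*

*Proof.* Write $\Pi_i=\{e_{i1},\dots,e_{i\ell_i}\}$. Consider the affine space over $\mathbb Z$ whose coordinates are the coefficients of two polynomials $P,Q$ of degree at most $n$ and the variables $c_i,\lambda_i,x_{ij}$. Let $Y$ be the subscheme defined by
$$P-c_iQ=\lambda_i\prod_j(z-x_{ij})^{e_{ij}},\qquad 1\le i\le k, \tag{4}$$
and by the following open conditions: the $c_i$ are distinct, the $\lambda_i$ are non-zero, and $P,Q$ are coprime as binary forms of degree $n$. Nothing is imposed on the simple partitions.

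A complex point of $Y$ gives a function $P/Q$ of degree $n$ whose partition over $c_i$ arises from $\Pi_i$ by merging some parts. By Lemma 2.1(a) we can split these parts again and break all other critical points into simple ones. By (1) the resulting passport is $\Pi$. So it suffices to show that $Y(\mathbb C)\neq\emptyset$.

There are $2n+2+2k+\sum\ell_i$ variables and $k(n+1)$ equations, and $\sum\ell_i=kn-(2n-2-s)$. Hence every irreducible component of $Y$ has Krull dimension at least $s+k+5$. We will show that the fibre $Y_p$ over $\mathbb F_p$ is non-empty and has dimension at most $s+k+4$. A component of $Y$ meeting $Y_p$ then dominates $\operatorname{Spec}\mathbb Z$, and so has a complex point.

Since $p>m$, the group $S_m$ has order prime to $p$. By Grothendieck's theorem, the prime-to-$p$ fundamental group of a punctured line has the same presentation by inertia generators in characteristic $p$ as over $\mathbb C$ ([5], Exposé XIII, Corollaire 2.12). Hence there is $g\in\overline{\mathbb F}_p(z)$ of degree $m$ with the partitions $G_1,\dots,G_k$ over distinct points. After a change of coordinates these points and their preimages are finite. Then $P/Q=g^p$ gives a point of $Y_p$, at which the $x_{ij}$ belonging to one group coincide.

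To bound the dimension, put $\Delta=P'Q-PQ'$. Where $\Delta=0$, the coprime polynomials $P,Q$ are polynomials in $z^p$. Together with the $c_i$, they determine the other coordinates up to finitely many choices. So this locus has dimension at most $2m+2+k\le s+k+4$.

Now take a geometric point of $Y_p$ with $\Delta\ne0$. For each root $x$ of one of the polynomials (4), let $E_x$ be its multiplicity and $N_x$ the number of the $x_{ij}$ equal to $x$. Put $\varepsilon_x=1$ if all the corresponding $e_{ij}$ are divisible by $p$, and $\varepsilon_x=0$ otherwise. Then $\Delta$ vanishes at $x$ to order at least $E_x-1+\varepsilon_x$, so
$$D:=\sum_x(E_x-1+\varepsilon_x)\le2n-2.$$
A tangent vector along which the $c_i$ are constant satisfies
$$\dot P-c_i\dot Q=(P-c_iQ)\Big(\frac{\dot\lambda_i}{\lambda_i}-\sum_j\frac{e_{ij}\dot x_{ij}}{z-x_{ij}}\Big).$$
Therefore the polynomial $\dot PQ-P\dot Q$, of degree at most $2n$, also vanishes at each $x$ to order at least $E_x-1+\varepsilon_x$. So it lies in a space of dimension $2n+1-D$. It determines $(\dot P,\dot Q)$ up to a multiple of $(P,Q)$. In turn, $(\dot P,\dot Q)$ determines the $\dot\lambda_i$ and the sums $\sum_{x_{ij}=x}e_{ij}\dot x_{ij}$, which leaves $N_x-1+\varepsilon_x$ parameters for each $x$. Thus these tangent vectors form a space of dimension at most
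$$2n+2-\sum_x(E_x-N_x)=2n+2-\sum_iv(\Pi_i)=s+4.$$
Allowing the $c_i$ to vary, we see that the locus $\Delta\neq0$ also has dimension at most $s+k+4$. $\square$

For $m=1$ the hypotheses always hold, so this gives a short proof of the genus zero case of the theorem of [17].

## 4. Passports with few irregular parts

In this section $\Gamma$ is a fixed non-cyclic group. A part of the $i$-th partition, $1\le i\le3$, is called *regular* if it equals $a_i$.

**Proposition 4.1.** *Let $G$ be a passport of degree $m$ consisting of partitions $G_1,G_2,G_3$, of $r$ simple partitions, and of some further hooks. Suppose that $G_1,G_2,G_3$ have an irreducible $\Gamma$-labelling and contain $t$ irregular parts in all. If $r\ge5t^2$, then $G$ is realizable.*

*Proof.* Let $e_1,\dots,e_t$ be the irregular parts, in the order in which they occur in (2), and let $\omega_1,\dots,\omega_t$ be their vertices. Put $M_j=X_{\omega_j}^{e_j}$, and $\lambda_j=e_j/a_i$ if $e_j$ belongs to $G_i$. Let $R$ be the number of regular parts, and let $U-1$ be the total ramification of the further hooks. By (2) and (1),
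$$M_1\cdots M_t=(-1)^{m+R},\qquad r=t+R-m-U-1. \tag{5}$$
Choose $\lambda_0\in\{U,U+1\}$ congruent to $m+R$ modulo 2. Put $M_0=(-1)^{\lambda_0}$, and let $\omega_0$ be a point which is not a vertex. Then $M_0M_1\cdots M_t=1$.

Take distinct points $z_0,\dots,z_t\in\mathbb C$ and a local system on their complement in $\mathbb{CP}^1$ with local monodromies $M_j$. Choose $K_j\in SU(2)$ sending the first coordinate axis to $\omega_j$, and put $\lambda_j^*=\lambda_j+2t$. Extend the associated holomorphic bundle over $z_j$ by declaring its sections to be the vector functions
$$y=K_j\big(\zeta^{-\lambda_j^*/2}\phi_1,\ \zeta^{\lambda_j^*/2}\phi_2\big)^{T},\qquad \zeta=z-z_j,$$
with $\phi_1,\phi_2$ holomorphic. The extended bundle has rank 2 and trivial determinant. By the Riemann–Roch theorem it has a non-zero global section $y$. The corresponding multivalued map $w=[y]$ to $\mathbb{CP}^1$ has monodromy in $\Gamma$, and it is non-constant by irreducibility.

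The form $\det(y,dy)$ is single-valued and non-zero, with at most simple poles at the $z_j$. As a section of the bundle of such forms it has $t-1$ zeros. Let $\alpha_j,\beta_j$ be the orders of $\phi_1,\phi_2$ at $z_j$. Near $z_j$ the form equals
$$\phi_1\phi_2\,\big(\lambda_j^*+\beta_j-\alpha_j+O(\zeta)\big)\,d\zeta/\zeta .$$
Hence $\alpha_j+\beta_j\le t-1$, and $\mu_j:=\lambda_j^*+\beta_j-\alpha_j$ exceeds $\lambda_j$ by a positive integer. So the section has order exactly $\alpha_j+\beta_j$ at $z_j$, and $w$ tends to $\omega_j$ with exponent $\mu_j$. At any other point $z$, if $y$ vanishes to order $d_z$ and $w$ has local degree $1+k_z$, the form has order $2d_z+k_z$. Thus
$$\sum_{j=0}^t(\alpha_j+\beta_j)+\sum_z(2d_z+k_z)=t-1. \tag{6}$$

The function $f=\theta\circ w$ is rational. We split its critical points by Lemma 2.1(a), as follows.

- At $z_j$ with $j\geq1$, it has local degree $a_i\mu_j$ over $c_i$. We split this into $e_j$ and $\mu_j-\lambda_j$ regular parts.
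- At $z_0$ it has local degree $\mu_0>U$ over a point different from $c_1,c_2,c_3$. We turn this into the further hooks of $G$ and $\mu_0-U$ simple partitions.
- At any other point $z$, it has local degree $a_i(1+k_z)$ over some $c_i$, or $1+k_z$ elsewhere. We split this into $1+k_z$ regular parts or ones, respectively.

We obtain a realizable passport with the same irregular parts and further hooks as $G$, and with
$$r_0=2t(t+1)+(\lambda_0-U)+\sum_{j=0}^t(\beta_j-\alpha_j)+\sum_zk_z$$
simple partitions. By (5) and (6), $r_0\le2t^2+3t\le r$ and $r_0\equiv\lambda_0-U+t-1\equiv r\pmod 2$.

Attach $(r-r_0)/2$ copies of $\theta$ by Lemma 2.1(b). Now there are $r$ simple partitions. Since $\sum1/a_i\ne1$, formula (1) determines the degree from the irregular parts, the further hooks and $r$. So the degree is $m$ and the passport is $G$. $\square$

The next lemma shows that an irreducible labelling is guaranteed by a bounded number of parts.

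**Lemma 4.2.** *Let $\Pi_1,\Pi_2,\Pi_3$ belong to an unobstructed passport of degree $n$. There is a set $W$ of at most $1240$ of their irregular parts with the following property. Let $p\equiv1\pmod{120}$ and $pm\equiv n\pmod{|\Gamma|}$. Let $G_1,G_2,G_3$ be partitions of $m$ such that $G_i$ consists of one part $e'$ with $pe'\equiv e\pmod{a_i}$ for each $e\in W\cap\Pi_i$, of regular parts, and of at most one more part. Then $G_1,G_2,G_3$ have an irreducible $\Gamma$-labelling.*

*Proof.* Let first $\Gamma$ be $A_4$, $S_4$ or $A_5$. For a set $W$ of parts let $w_i$ be the sum of $W\cap\Pi_i$. Call $W$ *good* if $w_i\equiv n\pmod{a_i}$ for each $i$, and its parts can be given vertices so that the matrices $X_\omega^e$ have no common eigenline and, in some order,
$$\prod_{e\in W}X_{\omega(e)}^e=(-1)^{n+\sum(n-w_i)/a_i}.$$
By condition 3) the set of all parts is good. Let $W$ be a minimal good set. Clearly, no part in $W\cap\Pi_i$ is divisible by $a_i$.

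Suppose that $a_i+1$ parts of $W\cap\Pi_i$ have the same vertex and the same residue modulo $a_i$. Move their matrices to the front of the product, conjugating the factors they pass. This changes neither the types of the vertices nor the group generated. Deleting $a_i$ of these parts leaves a good set, which is impossible. There are at most 62 vertices and 4 non-zero residues, so $|W|\le62\cdot4\cdot5=1240$.

Since $|\Gamma|$ divides 120, we have $m\equiv n\pmod{|\Gamma|}$ and $e'\equiv e\pmod{a_i}$. It follows that all other parts of $G_i$ are divisible by $a_i$. Give $e'$ the vertex of $e$, and give the other parts arbitrary vertices. The product of all the matrices is $(-1)^N$, where
$$N=n+\sum\frac{n-w_i}{a_i}+\sum\frac{m-w_i}{a_i}\equiv n+(m-n)\Big(1+\frac2{|\Gamma|}\Big)\equiv m\pmod2.$$
So we have an irreducible labelling.

Now let $(a_1,a_2,a_3)=(2,2,d)$. From each of $\Pi_1,\Pi_2$ put into $W$ four odd parts, or all of them if there are fewer. Add a part of $\Pi_3$ not divisible by $d$, if there is one.

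The vertices of types 1 and 2 are the points $\exp(\pi\sqrt{-1}\,k/d)$, $k\in\mathbb Z/2d$, with $k$ even and odd respectively. Denote their matrices by $\xi_k$, and put $\rho=X_0$, the matrix of the vertex $0$ of type 3. Then
$$\xi_k^2=\rho^d=-1,\qquad \xi_k\xi_l=-\rho^{k-l}.$$
The number of odd parts in each of $G_1,G_2$ is congruent to $m$ modulo 2. Their total number is therefore even, and it is positive by condition 1). Give them the vertices with indices $k_1,\dots,k_{2h}$, and give all parts of $G_3$ the vertex $0$. With the parts of $G_3$ placed last, the product in (2) equals
$$(-1)^m\rho^{\,m+k_1-k_2+\dots-k_{2h}}.$$
The exponent of $\rho$ is even. So it can be made divisible by $2d$ by adjusting any one $k_j$ within its parity class, and we obtain a labelling.

If $G_3$ has a part not divisible by $d$, this labelling is irreducible. Otherwise all parts of $\Pi_3$ are divisible by $d$, so $2h\ge4$ by condition 2). Moreover, if $d=2$, then both $G_1$ and $G_2$ have odd parts by condition 1). Hence we can choose two of the $k_j$ non-congruent modulo $d$, which ensures irreducibility, and adjust a third one. $\square$

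## 5. Spread passports

**Theorem 5.1.** *If $C$ is sufficiently large, then every unobstructed $C$-spread passport is realizable.*

*Proof.* Since $s<2n$, taking $C$ large forces $n$ to be as large as we wish. By Lemma 2.3 we may replace $\mathcal D$ with $s$ simple partitions. Let $\Pi_1,\dots,\Pi_k$ be the remaining partitions, completed by trivial ones so that $k\ge3$.

If some $\Pi_i$ has $\ell\le s+1$ parts, replace it with $\{n\}$ and delete $\ell-1$ simple partitions. Then (T) and Lemma 2.1(a) finish the proof. So assume that every $\Pi_i$ has more than $s$ parts.

By the prime number theorem for progressions, there is a prime $p\equiv1\pmod{120}$ with $\sqrt n<p<2\sqrt n$. Put
$$T=\lceil200n/s\rceil,\qquad L=2pT\log n.$$
For large $C$, inequality (3) gives
$$100\le T\le n^{1/4},\qquad L\log n\le1600\,s/C^2\le s/100.$$

*Step 1. Choice of the group.* Call a number $a\le T$ *frequent* in $\Pi_i$ if the parts of $\Pi_i$ equal to $a$ have sum at least $L$. In each $\Pi_i$, the number of parts which are at most $T$ and not frequent is less than $\sum_{a\le T}L/a\le s/100$. By (1), all the $\Pi_i$ together have at most $2n/T\le s/100$ parts greater than $T$. Hence every $\Pi_i$ has a frequent number. Let $a_i$ be the least one. Fewer than $s/100$ parts of $\Pi_i$ are smaller than $a_i$, so
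$$v(\Pi_i)\ge n-n/a_i-s/100 .$$
Since $\sum v(\Pi_i)=2n-2-s$, at most three of the $a_i$ exceed 1. If exactly three do, then the sum of their reciprocals exceeds 1. After renumbering, one of two cases occurs.

I. We have $a_1\ge a_2$, and $a_i=1$ for $i\ge3$. For each prime dividing both $a_1$ and $a_2$, use condition 1) to choose a part of $\Pi_1$ or $\Pi_2$ not divisible by it. Let $W$ be the set of chosen parts.

II. The numbers $a_1,a_2,a_3$ are the local degrees of $\theta_\Gamma$ for a non-cyclic group $\Gamma$, and $a_i=1$ for $i>3$. Here $|\Gamma|\le2T<p$. Let $W$ be the set given by Lemma 4.2.

In both cases $|W|\le\log n$, and no part in $W\cap\Pi_i$ equals $a_i$.

*Step 2. Making the degree divisible by $p$.* In case II choose $0\le j<p$ such that $p$ divides $n-j|\Gamma|$. Remove $j|\Gamma|/a_i$ parts equal to $a_i$ from each $\Pi_i$, and delete $2j$ simple partitions. If the new passport is realizable, then so is the old one: attach $j$ copies of $\theta_\Gamma$ by Lemma 2.1(b).

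In case I choose $0\le j<p$ such that $p$ divides $n-ja_2$. In $\Pi_1$ replace $j+1$ parts equal to $a_1$ by the single part $u=(j+1)a_1-ja_2>0$. Remove $j$ parts equal to $a_2$ from $\Pi_2$ and $ja_2$ ones from every other partition, and delete $2j$ simple partitions. To recover the old passport, attach $j$ copies of $z^{a_2}$ to the part $u$ by Lemma 2.1(b). Then split the resulting part $(j+1)a_1$ into $j+1$ equal parts.

So it suffices to realize the new passport. It has degree $pm$ with $m<\sqrt n<p$. It consists of partitions $\Pi'_1,\dots,\Pi_k'$ and of $s'\ge s-2p\ge0.9s$ simple partitions. The parts equal to $a_i$ which were removed from $\Pi_i$ have sum at most $2pT$.

*Step 3. Grouping the parts.* Fix $i$ and write $a=a_i$. Call a group of parts of $\Pi_i'$ a *box* if its sum is $pa$ and all its parts are at least $a$. A box has at most $p$ parts. We form the groups as follows.

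(i) Complete each part from $W$, by fewer than $p$ copies of $a$, to a group with sum divisible by $p$. This is possible because $a<p$.

(ii) Consider the parts $e\notin W$ with $a<e\le T$. Any $a$ integers contain a non-empty subset with sum divisible by $a$. So all but fewer than $a$ of these parts can be divided into packets, each with sum divisible by $a$ and at most $aT$. Put the packets one after another into containers of capacity $pa$, opening a new container when a packet does not fit. Every container but the last has free space less than $aT\le pa/2$. So the total free space is at most
$$\frac{2n}{pa}\,aT+pa\le3pT.$$
Fill it with copies of $a$, so that every container becomes a box.

(iii) From the remaining copies of $a$ form as many boxes as possible.

(iv) Put all remaining parts, if there are any, into one last group. Its sum is divisible by $p$, because the degree is.

Since $L\ge(6+|W|)pT$, there are enough copies of $a$ for (i), for (ii), and for at least one box in (iii). Let $G_i$ be the partition of $m$ formed by the sums of the groups divided by $p$. It consists of at least one part equal to $a_i$, of one part $e'$ with $pe'\equiv e\pmod{a_i}$ for each $e\in W\cap\Pi_i$, and of at most one more part.

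Let $\ell_i$ be the number of parts of $\Pi_i'$, and let $\sigma_i$ be the number of those which differ from $a_i$ and lie in groups of type (i) or (iv). Each such group contains fewer than $p$ copies of $a_i$. Therefore $G_i$ has at least $(\ell_i-\sigma_i)/p$ parts.

The parts counted by $\sigma_i$ belong to $W$, or are smaller than $a_i$, or are greater than $T$, or are left over in (ii). The second and fourth possibilities occur for at most three indices $i$. Allowing for the part $u$, we get
$$\sum\sigma_i\le\log n+\frac{3s}{100}+\frac{s}{100}+3T+1\le\frac s{10}.$$
Consequently
$$\sum v(G_i)\le\frac1p\Big(\sum v(\Pi'_i)+\sum\sigma_i\Big)\le2m-\frac{0.8\,s}p .$$
So $G_1,\dots,G_k$, together with $r$ simple partitions, form a passport $G$ of degree $m$, where
$$r\ge0.8\,s/p-2\ge n^{1/4}.$$

*Step 4. Realization.* In case I the partitions $G_i$ with $i\ge3$ are hooks or trivial. A prime dividing all parts of $G_1$ and $G_2$ would divide $a_1$ and $a_2$, and then also all parts in $W$. This contradicts the choice of $W$. So $G$ is realizable by (SX); if $G_1$ or $G_2$ is trivial, we use one of the simple partitions in its place.

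In case II the partitions $G_i$ with $i>3$ are hooks or trivial. The partitions $G_1,G_2,G_3$ have $t\le1243$ irregular parts, and by Lemma 4.2 they have an irreducible labelling. Since $r\ge5t^2$ for large $n$, the passport $G$ is realizable by Proposition 4.1.

Finally, $p>m$ and $s'\ge2m-2$. So the new passport is realizable by Proposition 3.1. $\square$

*Proof of the Theorem.* The first statement is Theorem 5.1. Since compositions preserve realizability, it implies the "if" part of the second statement. Conversely, let $f$ realize an obstructed $C$-spread passport. By Lemmas 2.4 and 2.5, $f=F\circ h$, where $F$ is a Klein function and the passport of $h$ is $C$-spread and of smaller degree. Induction on the degree completes the proof. $\square$

*Proof of the Corollary.* Conditions 1) and 2) clearly hold. To check 3), take a triple $\Lambda_1,\Lambda_2,\Lambda_3$, an odd part $e_1$ of $\Lambda_1$, and a part $e_2$ of $\Lambda_2$ not divisible by 3. As their vertices vary, the corresponding rotations run through conjugacy classes of elements of orders 2 and 3. In each of $A_4,S_4,A_5$, the products of two such elements include all non-identity elements of a coset of the commutator subgroup.

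Give the other parts arbitrary vertices, and let $g$ be the product of their rotations. The product of all the rotations lies in the commutator subgroup, since each partition has sum $n$ and the three standard generators of $\Gamma$ have product 1. So $g^{-1}$ lies in the coset above. For $A_4$ and $S_4$ this coset does not contain the identity. For $A_5$ we can ensure $g\neq1$ by moving the vertex of a part of $\Lambda_3$ not divisible by 5.

Hence the vertices of $e_1$ and $e_2$ can be chosen so that the product in (2) is $\pm1$. Replacing the vertex of $e_1$ by its antipode, which has the same type, changes the sign, so we obtain a labelling. It is irreducible because $\Gamma$ has no element of order 6. $\square$

## References

[1] F. Baroni, C. Petronio, *Solution of the Hurwitz problem with a length-2 partition*, Illinois J. Math. 68 (2024), 479–511.

[2] G. Boccara, *Cycles comme produit de deux permutations de classes données*, Discrete Math. 38 (1982), 129–142.

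[3] A. Edmonds, R. Kulkarni, R. Stong, *Realizability of branched coverings of surfaces*, Trans. Amer. Math. Soc. 282 (1984), 773–790.

[4] D. Gallo, M. Kapovich, A. Marden, *The monodromy groups of Schwarzian equations on closed Riemann surfaces*, Ann. of Math. 151 (2000), 625–704.

[5] A. Grothendieck, *Revêtements étales et groupe fondamental (SGA 1)*, Lecture Notes in Math. 224, Springer, 1971.

[6] A. Hurwitz, *Ueber Riemann'sche Flächen mit gegebenen Verzweigungspunkten*, Math. Ann. 39 (1891), 1–60.

[7] F. Klein, *Vorlesungen über das Ikosaeder*, Teubner, 1884.

[8] T. Le Fils, *Holonomy of complex projective structures on surfaces with prescribed branch data*, arXiv:2103.11451.

[9] X. Liu, T. Sun, B. Xu, Y. Ye, Y. Zhou, *Reduction of Zieve's conjecture on the Hurwitz problem to three branch points*, arXiv:2609.23663.

[10] G. Mondello, D. Panov, *Spherical metrics with conical singularities on a 2-sphere: angle constraints*, Int. Math. Res. Not. 2016, 4937–4995.

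[11] E. F. Moore, *Gedanken-experiments on sequential machines*, in: Automata Studies, Princeton Univ. Press, 1956, 129–153.

[12] M. Ohtsuki, *On the number of apparent singularities of a linear differential equation*, Tokyo J. Math. 5 (1982), 23–29.

[13] F. Pakovich, *Solution of the Hurwitz problem for Laurent polynomials*, J. Knot Theory Ramifications 18 (2009), 271–302.

[14] F. Pakovich, *Hurwitz existence problem and fiber products*, arXiv:2408.10874.

[15] M. A. Pascali, C. Petronio, *Surface branched covers and geometric 2-orbifolds*, Trans. Amer. Math. Soc. 361 (2009), 5885–5920.

[16] C. Petronio, *The Hurwitz existence problem for surface branched covers*, Winter Braids Lect. Notes 7 (2020), Course II, 1–43.

[17] J. Song, H. Wen, Z. Zhang, *The Hurwitz existence problem in prime degree*, arXiv:2609.20572.

[18] J. Song, B. Xu, *On rational functions with more than three branch points*, arXiv:1510.06291.

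[19] R. Thom, *L'équivalence d'une fonction différentiable et d'un polynôme*, Topology 3, suppl. 2 (1965), 297–307.

[20] Z. Wei, *Structure and realizability for rational maps*, arXiv:2511.06784.
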